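\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[UKenglish]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{criterion}[theorem]{Criterion}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sfl}{sf}

\begin{document}

\title{Irreducible instantons for a dense set of holonomy $\G$ metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a method for producing $\G$-instantons with holonomy $\SU(2)$ over compact manifolds with holonomy $\G$, which does not require the metric to be near a degenerate limit. For Joyce's first example, and several others, it yields such instantons for a dense set of metrics in an entire connected component of the moduli space. Indeed, for a suitable line bundle $L$, every open set of metrics contains solutions on $L^k\oplus L^{-k}$ for all large $k$.

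The instantons bifurcate from reducible ones. We show that this must happen on any compact $\G$-manifold with $b_1=0$ for which a quartic Chern--Simons invariant of harmonic $2$-forms varies with the metric. This invariant is real analytic on the moduli space, and we compute its leading term in the Kummer construction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the existence of irreducible $\G$-instantons over compact manifolds with holonomy $\G$, in the interior of the moduli space of such metrics. If $\varphi$ is a torsion-free $\G$-structure and $\psi=*\varphi$, a \emph{$\G$-instanton} is a connection $A$ with $F_A\wedge\psi=0$. Donaldson, Thomas and Segal \cite{DT,DS} proposed to count these connections and to follow the count as $\varphi$ moves.

Such a programme needs examples. Jardim, Menet, Prata and S\'a Earp \cite{JMPS} construct asymptotically stable bundles over building blocks for this purpose. Their bundles carry instantons by \cite{SE}, and suitably matching pairs can be glued over twisted connected sums with a long neck \cite{SEW}; compact examples were obtained in this way in \cite{W2,MNS}. Other gluing constructions, due to Walpuski \cite{W1} and Platt \cite{P2}, apply to resolutions of orbifolds with a small exceptional set. To our knowledge, apart from connections derived from the Levi-Civita connection or from flat or abelian ones, all published examples over compact manifolds with holonomy $\G$ require the metric to be close to a degenerate limit.

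We remove this restriction. Let $M$ be Joyce's manifold with $(b_2,b_3)=(12,43)$, or one of his manifolds with $(b_2,b_3)=(8+l,47-l)$, $1\le l\le8$ \cite{J1}. Let $\T$ be the \emph{whole} connected component of the moduli space which contains his metrics. Our main result, Theorem \ref{thm:main}, provides a line bundle $L\to M$ with the following property. \emph{For every non-empty open set $U\subset\T$ and every sufficiently large $k$, the bundle $L^k\oplus L^{-k}$ carries a $\G$-instanton with holonomy $\SU(2)$, for some $\varphi\in U$.} For the first manifold, the component also contains twisted connected sums \cite{KN}, so the result covers both kinds of degenerate limit and the region between them.

The bundle $L^k\oplus L^{-k}$ has a reducible instanton for every $\varphi$. Along a path of metrics, the spectral flow of its linearised operator is, to leading order, a multiple of $k^4$ times the change in a Chern--Simons invariant $Q_\varphi(c_1(L))$. The kernel has dimension only $O(k^{7/2})$, and this discrepancy forces irreducible solutions to branch off. The difficulty is to show that $Q$ does change within the finite-dimensional family of torsion-free structures, none of which is known explicitly. We prove this by computing its leading term at the orbifold limit. Analyticity then carries the conclusion over the whole component.

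Several ingredients have precedents. Taubes used the large spectral flow of a reducible solution to obtain irreducible Seiberg--Witten solutions \cite{T2}, and we adapt his heat kernel calculation \cite{T1}. The principle that spectral flow causes bifurcation is due to Fitzpatrick, Pejsachowicz and Recht \cite{FPR}. Ball and Oliveira \cite{BO} found irreducible $\G$-instantons merging into reducible ones for homogeneous $\G$-structures with torsion. Walpuski \cite{W3} gave a different, conditional, mechanism creating instantons in one-parameter families, by bubbling.

\subsection*{Outline}
In \emph{Section \ref{sec:bif}} we prove a bifurcation criterion which needs no transversality and allows a kernel along the whole path. In \emph{Section \ref{sec:Q}} we define $Q$ and derive an existence criterion for all compact $\G$-manifolds with $b_1=0$. \emph{Section \ref{sec:kummer}} expresses the leading term of $Q$ in a Kummer construction as an integral over a singular torus. In \emph{Section \ref{sec:ex}} we show that this integral is non-zero for Joyce's examples.

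\section{The generalised bifurcation criterion}\label{sec:bif}

Throughout, $M$ is a closed connected $7$-manifold with $b_1(M)=0$, and $\varphi$ is a torsion-free $\G$-structure. We recall some facts from \cite[Chapter 10]{J2}. The metric of $\varphi$ is Ricci-flat. A $2$-form $F$ lies in $\Lambda^2_{14}$ if $F\wedge\psi=0$, or equivalently if $F+*(\varphi\wedge F)=0$. Since $b_1=0$, a closed $2$-form lies in $\Lambda^2_{14}$ if and only if it is harmonic. Hence every Hermitian line bundle has a $\G$-instanton, unique up to gauge.

For a unitary connection $\theta$ on a line bundle, the operator
\begin{equation}\label{eq:D}
D(\xi,a)=\big(d_\theta^*a,\ d_\theta\xi+*(\psi\wedge d_\theta a)\big)
\end{equation}
on twisted $0$- and $1$-forms is the twisted Dirac operator, the spinor bundle being $\Lambda^0\oplus\Lambda^1$. Writing $c$ for Clifford multiplication, we have
\begin{equation}\label{eq:lich}
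D^2=\nabla^*\nabla+c(F_\theta).
\end{equation}
For the trivial connection, $\ker D$ consists of the constant functions.

\subsection{Bifurcation with degenerate endpoints}

Let $\varphi_u$, $u\in[0,1]$, be a smooth path of torsion-free $\G$-structures. Let $L$ be a Hermitian line bundle whose first Chern class is not torsion, with a smooth path of instantons $\theta_u$. These induce reducible instantons $B_u$ on the $\SU(2)$-bundle $E=L\oplus L^{-1}$. Denote by $D_u$ the operator (\ref{eq:D}) twisted by $L^2$. Its spectral flow $\sfl(D_u)$ is the net number of eigenvalues passing from $(-\infty,0)$ to $[0,\infty)$. Multiplicities and dimensions of kernels are complex.

\begin{definition}
We call $u_*\in[0,1]$ a \emph{bifurcation point} for $E$ if there are $u_n\to u_*$ and $\G$-instantons $A_n$ on $E\to(M,\varphi_{u_n})$, with holonomy group $\SU(2)$, such that $A_n\to B_{u_*}$ smoothly.
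\end{definition}

The abstract theorems of \cite{FPR,PW} assume that the Hessian is invertible at both ends of the path. We cannot arrange this while keeping $\varphi$ torsion-free, so we use the following version.

\begin{theorem}\label{thm:bif}
If $|\sfl(D_u)|>\max\{\dim\ker D_0,\dim\ker D_1\}$, then there is a bifurcation point for $E$.
\end{theorem}

We prove this in the next two subsections.

\subsection{The gauge-fixed functional}

Split $\mathfrak{su}(E)=i\R\oplus L^2$ into diagonal and off-diagonal parts. Let $\mathcal X$ be the space of $\mathfrak{su}(E)$-valued pairs $(\xi,a)$ of class $C^{1,1/2}$ such that the diagonal part of $\xi$ has mean zero, for some fixed volume form. With $B=B_u$ and the metric of $\varphi_u$, put
$$
S_u(\xi,a)=\int_M\Big\langle a,\ d_B\xi+*\big(\psi_u\wedge(\tfrac12d_Ba+\tfrac16[a\wedge a])\big)\Big\rangle\,\mathrm{vol}.
$$
Adding a diagonal constant to $\xi$ does not change this expression. So the critical points of $S_u$ on $\mathcal X$ are the solutions of the elliptic system
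\begin{equation}\label{eq:crit}
d_B^*a=0,\qquad d_B\xi+*(\psi_u\wedge F_{B+a})=0.
\end{equation}

\begin{lemma}\label{lem:irr}
If $u_n\to u_*$, and $(\xi_n,a_n)\to0$ are non-zero critical points of $S_{u_n}$, then $u_*$ is a bifurcation point.
\end{lemma}

\begin{proof}
By elliptic regularity the convergence is smooth. Write $B=B_{u_n}$ and $A_n=B+a_n$. The Bianchi identity and (\ref{eq:crit}) give $d_{A_n}^*d_B\xi_n=0$, so
$$
\|d_B\xi_n\|^2=-\langle d_B\xi_n,[a_n,\xi_n]\rangle.
$$
Here and below, unmarked norms are $L^2$ norms. Since $\theta_u$ is not flat, $\|\xi\|\le C\|d_B\xi\|$ on $\mathcal X$. Thus, for large $n$, we have $\xi_n=0$ and $a_n\ne0$, and $A_n$ is a non-flat instanton.

Suppose that along a subsequence the holonomy of $A_n$ is not $\SU(2)$. Its identity component is then a circle, so $\mathfrak{su}(E)$ has an $A_n$-parallel real line subbundle. The projections onto these subbundles subconverge smoothly to a $B_{u_*}$-parallel projection of rank one, which must be the projection onto the diagonal. Hence gauge transformations tending to the identity make $A_n$ diagonal. The resulting instanton on $L$ differs from $\theta_{u_n}$ by a small exact form.

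Therefore $a_n=e^{-\eta_n}d_Be^{\eta_n}$, with $\eta_n\to0$ smoothly. The gauge condition gives
$$
0=\langle a_n,d_B\eta_n\rangle=(1+o(1))\|d_B\eta_n\|^2 .
$$
So $a_n=0$ for large $n$, a contradiction.
\end{proof}

\subsection{Critical groups}

Let $f$ be a smooth function near $0\in\R^m$, with an isolated critical point at $0$ and $f(0)=0$. Its \emph{critical groups} are
$$
C_j(f)=H_j\big(\{f\le0\},\{f\le0\}\setminus\{0\};\mathbb Q\big).
$$
We need three standard properties \cite[Chapters I, II]{Ch}, \cite[Chapter 8]{MW}.
\begin{enumerate}[(a)]
\item They are constant in a $C^2$-continuous family of functions for which $0$ is the only critical point in a fixed neighbourhood.
\item If the Hessian has $\nu$ negative eigenvalues, and $f^0$ is the Lyapunov--Schmidt reduction of $f$ to its kernel, then $C_j(f)=C_{j-\nu}(f^0)$.
\item They are finite-dimensional and vanish unless $0\le j\le m$. Their Euler characteristic is the local degree of $\nabla f$.
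\end{enumerate}
If $f$ is even, this degree is odd by Borsuk's theorem, so some $C_j(f)$ is non-zero.

\begin{proof}[Proof of Theorem \ref{thm:bif}]
Suppose there is no bifurcation point. By Lemma \ref{lem:irr}, there is a ball about $0\in\mathcal X$ in which no $S_u$ has a non-zero critical point.

The Hessian of $S_u$ at $0$ is the sum of a diagonal part, which is non-degenerate on $\mathcal X$, and of $D_u$, regarded as a real operator. Let $V$ be a finite-dimensional space of smooth off-diagonal pairs. Let $W\subset\mathcal X$ be a complement of $V$ which is the $L^2$-orthogonal of another such space, and assume that the Hessian is non-degenerate on $W$. By the implicit function theorem, the equation $dS_u(v+w)|_W=0$ has a unique small solution $w(v)\in W$ for small $v\in V$. Set
$$
f(v)=S_u(v+w(v)).
$$
This reduced function depends continuously on $(u,V,W)$. Its only critical point near $0$ is $0$, locally uniformly in these data. It is even, because conjugation by $\operatorname{diag}(i,-i)$ preserves $S_u$ and $W$ and acts as $-1$ on $V$.

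First take $V=\ker D_u$. The Hessian is non-degenerate on all complements $W$ as above, and these form an affine space. By (a), the critical groups do not depend on $W$. Let $\mu(u)$ be the least degree in which they are non-zero. By (c) and evenness, $\mu(u)$ exists and
\begin{equation}\label{eq:mu}
0\le\mu(u)\le2\dim\ker D_u .
\end{equation}

Now fix $u_0$, and choose $\epsilon>0$ so that $D_{u_0}$ has no non-zero eigenvalue in $[-\epsilon,\epsilon]$. For $u$ near $u_0$, let $V_u$ be the sum of the eigenspaces of $D_u$ with eigenvalue in this interval, and let $W_u$ be its orthogonal complement. The reduced function $f_u$ has Hessian $D_u|_{V_u}$. Reducing $f_u$ further to $\ker D_u$ gives one of the functions used to define $\mu(u)$. So (a) and (b) imply
$$
\mu(u_0)=\mu(u)+2n(u),
$$
where $n(u)$ is the number of eigenvalues of $D_u$ in $(-\epsilon,0)$. The spectral flow from $u_0$ to $u$ is $-n(u)$. Covering $[0,1]$ by such neighbourhoods, we obtain $2\sfl(D_u)=\mu(1)-\mu(0)$. By (\ref{eq:mu}), this contradicts the hypothesis.
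\end{proof}

\section{Irreducible instantons from the Chern--Simons quartic}\label{sec:Q}

By the \emph{moduli space} we mean the space of torsion-free $\G$-structures modulo diffeomorphisms isotopic to the identity. The map $\varphi\mapsto[\varphi]$ is a local diffeomorphism from it to $H^3(M,\R)$ \cite[Theorem 10.4.4]{J2}, and so makes it a real analytic manifold.

\subsection{The quartic}

Choose closed representatives $\varpi$ of the classes $x\in H^2(M,\R)$, linearly in $x$. Write the $\varphi$-harmonic representative of $x$ as $\omega=\varpi+da$.

\begin{definition}
The \emph{Chern--Simons quartic} of $\varphi$ is the polynomial
$$
Q_\varphi(x)=4\int_0^1\!\!\int_M a\wedge(\varpi+s\,da)^3\,ds .
$$
\end{definition}

This is the usual transgression of $x^4$, cf.\ \cite{CS}. It does not depend on the choice of $a$, since $b_1=0$. Along a path of $\G$-structures, an integration by parts gives
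\begin{equation}\label{eq:dQ}
\dot Q(x)=4\int_0^1\frac{d}{ds}\Big(s\int_M\dot a\wedge(\varpi+s\,da)^3\Big)ds=4\int_M\dot a\wedge\omega^3 .
\end{equation}
In particular, the variation of $Q$ does not depend on the choice of $\varpi$.

\begin{lemma}\label{lem:an}
For each $x$, the function $\varphi\mapsto Q_\varphi(x)$ is well defined and real analytic on the moduli space.
\end{lemma}

\begin{proof}
Along an isotopy generated by a vector field $v$ we may take $\dot a=\iota_v\omega$. Then $4\dot a\wedge\omega^3=\iota_v(\omega^4)=0$, so $Q$ descends.

By \cite[\S10.4]{J2}, the moduli space near $\varphi$ is parametrised by $\varphi+h+d\eta(h)$. Here $h$ is a small harmonic $3$-form, and $\eta(h)$ is the small solution, orthogonal to harmonic forms, of
$$
\Delta\eta=*d\big(N(h+d\eta)\big),
$$
where $N$ is, up to sign, the non-linear part of the real analytic pointwise map $\varphi\mapsto*_\varphi\varphi$. The analytic implicit function theorem shows that $\eta(h)\in C^{2,1/2}$ is analytic in $h$. Hence so is the Hodge star $*_h\in C^{1,1/2}$.

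The operator $d*_hd$, from $\varphi$-coexact $1$-forms of class $C^{2,1/2}$ to exact $6$-forms of class $C^{0,1/2}$, is invertible and analytic in $h$. So the solution $a$ of $d*_h(\varpi+da)=0$ is analytic in $h$. Finally, $Q$ is a continuous polynomial in $a$.
\end{proof}

\subsection{Asymptotic spectral flow}

The next result is a variant of Taubes's formula \cite{T1}; see also \cite{Sa,DL}. Here the metric varies along the path and the bundle varies with $k$, so we include a proof. It uses the heat regularisation of spectral flow from \cite{Ge,T1}.

\begin{proposition}\label{prop:sf}
Let $\varphi_u$, $u\in[0,1]$, be a smooth path of torsion-free $\G$-structures, and let $x=c_1(L)$. Let $D_{u,k}$ be the operator \textup{(\ref{eq:D})} twisted by the instanton on $L^k$. Then, as $k\to\infty$, we have $\dim\ker D_{u,k}=O(k^{7/2})$ and
$$
\sfl(D_{u,k})=\pm\frac{k^4}{24}\big(Q_{\varphi_1}(x)-Q_{\varphi_0}(x)\big)+o(k^4).
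$$
\end{proposition}

\begin{proof}
Write $D=D_{u,k}$, and let $F=-2\pi i\,\omega_u$ be the curvature of $L$. By (\ref{eq:lich}) and Kato's inequality, the kernel of $e^{-sD^2}$ is bounded by $e^{Cks}$ times the scalar heat kernel. Thus
\begin{equation}\label{eq:heat}
|e^{-D^2/k}(p,p)|\le Ck^{7/2},\qquad \Tr e^{-D^2/2k}\le Ck^{7/2},
\end{equation}
uniformly in $u$ and $p$. This proves the bound on the kernel.

Identify the $L^2$ spaces for different $u$ by bundle maps of $\Lambda^0\oplus\Lambda^1$ which are unitary on $L^2$. Define
$$
h(\lambda)=(\pi k)^{-1/2}\int_\lambda^\infty e^{-s^2/k}ds\quad(\lambda\ge0),\qquad h(\lambda)=-h(-\lambda)\quad(\lambda<0).
$$
Then $|h(\lambda)|\le e^{-\lambda^2/k}$. Moreover $h-1_{[0,\infty)}$ is smooth, with derivative $-(\pi k)^{-1/2}e^{-\lambda^2/k}$. Therefore
\begin{equation}\label{eq:sf}
\sfl(D_{u,k})=\Big[\Tr h(D_{u,k})\Big]_{u=0}^{u=1}+\frac1{\sqrt{\pi k}}\int_0^1\Tr\big(\dot De^{-D^2/k}\big)\,du .
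\end{equation}
The first term is $O(k^{7/2})$ by (\ref{eq:heat}).

We may choose the connections so that $\dot\theta_u=-2\pi i\,\dot a_u$. Then $\dot D=-2\pi ik\,c(\dot a)+P$, where $|Pz|\le C(|\nabla z|+|z|)$ with $C$ independent of $k$. By (\ref{eq:lich}), a unit eigenvector $z$ with eigenvalue $\lambda$ satisfies $\|\nabla z\|^2\le\lambda^2+Ck$. Hence
$$
\big|\Tr(Pe^{-D^2/k})\big|\le C\sum_\lambda(\lambda^2+k)^{1/2}e^{-\lambda^2/k}\le Ck^{1/2}\Tr e^{-D^2/2k}.
$$
So $P$ also contributes $O(k^{7/2})$ to (\ref{eq:sf}).

At a point $p$, choose an oriented orthonormal coframe with $F=-i\sum_{j=1}^3b_j\,e^{2j-1}\wedge e^{2j}$, and put $\varepsilon_j=i\,c(e^{2j-1})c(e^{2j})$. These are commuting involutions. Use normal coordinates and radial gauge at $p$, and dilate by $\sqrt k$. Then $D^2/k$ converges to the operator on $\R^7$ with constant field $F(p)$. The standard convergence of heat kernels under this rescaling, with Mehler's formula \cite{Bi}, \cite[\S1.6]{MM}, gives
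$$
k^{-7/2}e^{-D^2/k}(p,p)\longrightarrow(4\pi)^{-7/2}\prod_{j=1}^3\frac{b_j}{\sinh b_j}\,(\cosh b_j+\varepsilon_j\sinh b_j).
$$
The only non-empty product of distinct $c(e^j)$ with non-zero trace is $c(e^1)\cdots c(e^7)=\pm1$, where the sign is universal. Thus, with $\dot a_7$ the $e^7$-component of $\dot a$,
$$
\frac{k^{-4}}{\sqrt{\pi k}}\tr\big(-2\pi ik\,c(\dot a)\,e^{-D^2/k}(p,p)\big)\longrightarrow\pm\frac{\dot a_7\,b_1b_2b_3}{8\pi^3}=\pm\frac16*(\dot a\wedge\omega^3).
$$
By (\ref{eq:heat}) we may integrate this limit over $[0,1]\times M$. The result follows from (\ref{eq:dQ}).
\end{proof}

\subsection{The existence criterion}

\begin{criterion}\label{crit}
Let $L$ be a line bundle over $M$, and put $x=c_1(L)$ and $E_k=L^k\oplus L^{-k}$.
\begin{enumerate}[(i)]
\item A smooth path of torsion-free $\G$-structures with $Q_{\varphi_0}(x)\ne Q_{\varphi_1}(x)$ contains a bifurcation point for $E_k$, for every sufficiently large $k$.
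\item Suppose $Q(x)$ is not constant on a connected component $\T$ of the moduli space, and let $U\subset\T$ be open and non-empty. For every sufficiently large $k$ there is $\varphi\in U$ for which $E_k$ carries a $\G$-instanton with holonomy $\SU(2)$.
\end{enumerate}
\end{criterion}

\begin{proof}
In (i), $x$ is not torsion. By Proposition \ref{prop:sf}, the spectral flow of $D_{u,2k}$ has order $k^4$, while its kernels have dimension $O(k^{7/2})$. So Theorem \ref{thm:bif} applies to $L^k$. In (ii), Lemma \ref{lem:an} shows that $Q(x)$ is not constant on any coordinate ball in $U$. Apply (i) to a segment in such a ball.
\end{proof}

The bundles $E_k$, $k\ge1$, are pairwise non-isomorphic, because $c_2(E_k)\cdot[\varphi]=k^2\|\omega\|^2$.

\section{The Chern--Simons quartic over Kummer constructions}\label{sec:kummer}

\subsection{Resolutions and dipoles}

Let $Y=T^7/\Gamma$ be a flat orbifold with $\G$-structure $\varphi_0$ and $b_1(Y)=0$. Assume that each component $S_j$ of the singular set has a neighbourhood modelled on $(T^3\times\R^4/\pm1)/H_j$, where the finite group $H_j$ acts freely on $T^3$. Let $r$ be the distance to the singular set.

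For each $j$, choose a constant unit vector $\zeta_j$ tangent to $T^3$ and preserved up to sign by $H_j$. The cross product with $\zeta_j$ is a complex structure $I$ on $\R^4$. For $z\in\R^4\setminus\{0\}$, put
$$
\sigma=\frac{\langle Iz,dz\rangle}{r^2},\qquad \lambda=\frac{\sigma}{r^2},\qquad\lambda_t=\frac{t^2\sigma}{\sqrt{r^4+t^4}}.
$$
The Eguchi--Hanson space $X_t$ is the blow-up of $(\R^4,I)/\pm1$, with K\"ahler form $\frac12d(\sqrt{r^4+t^4}\,\sigma)$. Its volume form is the Euclidean one. Note that $r^4$, $r^4\sigma$ and $d\sigma$ extend smoothly over the exceptional sphere. Hence $d\lambda_t$ extends to a smooth form $\nu_t$. This form is closed and anti-self-dual, it has non-zero integral over the sphere, and $|\nu_t|\le Ct^2(t+r)^{-4}$. Every harmonic $2$-form on $X_t$ which is $O(r^{-\delta})$ for some $\delta>0$ is a multiple of $\nu_t$ \cite[\S3]{P1}.

Replacing each $\R^4/\pm1$ by $X_t$ gives a manifold $M$, independent of $t$, with $b_1(M)=0$. Joyce constructs closed $\G$-structures $\hat\varphi_t$ on $M$, depending smoothly on $t$. They converge smoothly to $\varphi_0$ on compact subsets of the regular part $Y^{\rm reg}$. For a small fixed $\rho>0$, they equal the product structure of $T^3\times X_t$ on $\{r\le4\rho\}$. Put
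$$
\ell=t+\min\{r,4\rho\}.
$$
Balls about $p$ of radius a small fixed multiple of $\ell(p)$ have uniformly bounded geometry after rescaling to unit size.

\begin{theorem}[{\cite[Theorem 11.6.1]{J2}, \cite[\S4]{W1}}]\label{thm:joyce}
For small $t$ there are torsion-free $\G$-structures $\varphi_t$ on $M$ with $|\varphi_t-\hat\varphi_t|\le Ct^{1/2}$. The same bound holds in $C^{0,1/2}$ on each of the rescaled balls.
\end{theorem}

The structures $\varphi_t$ depend continuously on $t$. Indeed, they are limits of an iteration which converges in $W^{1,14}$, locally uniformly in $t$ \cite[Proposition 11.8.1]{J2}, and the elliptic equation solved by the limit improves this continuity to $C^\infty$. So they lie in one component $\T$ of the moduli space.

Call $S_j$ \emph{holomorphic} if $H_j$ fixes $\zeta_j$. In that case, each $3$-torus $T\subset T^7$ lying over $S_j$ carries a well-defined $\Gamma$-translate $\zeta_T$ of $\zeta_j$. Let $G_T$ be the Green function of $T$. It is invariant under translations along $T$, has constant Laplacian off $T$, and equals $1/(4\pi^2r^2)$ plus a smooth function near $T$.

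\begin{definition}
The \emph{dipole} of a holomorphic component $S_j$ is the $\Gamma$-invariant $1$-form
$$
A_j=-2\pi^2\sum_T\varphi_0(\zeta_T,\nabla G_T,\,\cdot\,).
$$
\end{definition}

Away from $S_j$ we have $d^*A_j=0$ and $\Delta A_j=0$, so $dA_j$ is closed and coclosed there. Near $S_j$, the difference $A_j-\lambda$ is smooth in the orbifold sense.

\begin{proposition}\label{prop:dipole}
Suppose that $S_1,S_2,S_3$ are distinct holomorphic components, that $H_3$ is trivial, and that
$$
\int_{S_3}A_1\wedge dA_2\ne0 .
$$
Then $Q(x)$ is non-constant on $\T$ for all $x\in H^2(M,\R)$ outside the zero set of a non-zero quartic polynomial.
\end{proposition}

The proof occupies the next three subsections. Norms and Hodge stars refer to $\varphi_t$ unless stated otherwise, and constants are independent of small $t$.

\subsection{Uniform estimates for exact $2$-forms}

We shall twice use the following observation. The singular set of $Y$ has codimension four, so there are cut-off functions vanishing near it which tend to $1$ and whose gradients tend to $0$ in $L^2$. Hence an identity $db=F$ or $d^*F=0$ between $L^2$ forms holds on $Y$ as soon as it holds on $Y^{\rm reg}$.

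\begin{lemma}\label{lem:poincare}
Every exact $2$-form $F$ on $M$ has a primitive $a$ with $\|a\|\le C\|F\|$.
\end{lemma}

\begin{proof}
Take $a$ coclosed, so that $\|\nabla a\|=\|F\|$ by Bochner's formula. If the claim fails, there are $t_n\to0$ and coclosed $a_n$ with $\|a_n\|=1$ and $\|\nabla a_n\|\to0$.

On $X_t$ we have the scale-invariant Hardy inequality $\int f^2(t+r)^{-2}\le C\int|df|^2$ for compactly supported $f$. Applying it to a cut-off of $|a_n|$ gives $\int_M|a_n|^2\ell^{-2}\le C$. So a fixed compact subset of $Y^{\rm reg}$ carries half of the mass of $|a_n|^2$.

A weak limit of $a_n$ is closed, coclosed and square integrable on $Y^{\rm reg}$. It is therefore harmonic on $Y$, and so vanishes. Since $da_n\to0$ in $L^2$ and $d*a_n=0$, the div-curl lemma gives $a_n\wedge*a_n\to0$ as distributions on $Y^{\rm reg}$. This is a contradiction.
\end{proof}

The next lemma says that exact harmonic forms hardly concentrate at the exceptional set. The forms $\nu_t$ show that exactness is needed.

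\begin{lemma}\label{lem:weight}
Let $0<\delta<1$. Let $F$ be a smooth exact $2$-form on $M$ which is coclosed on an open set $\Omega$, and put $s(p)=\min\{1,\operatorname{dist}(p,M\setminus\Omega)\}$. Then
$$
\ell^{\delta}s^4|F|\le C_\delta\|F\|_{L^2(\Omega)} .
$$
\end{lemma}

\begin{proof}
Otherwise there are $t_n,\Omega_n,F_n$ with $\|F_n\|_{L^2(\Omega_n)}\to0$, such that the left-hand side has maximum $1$, at a point $p_n$. Let $\ell_n,s_n$ be the values of $\ell,s$ at $p_n$. By Theorem \ref{thm:joyce} and interior Schauder estimates,
$$
1\le Cs_n^4\min\{\ell_n,s_n\}^{-7/2}\|F_n\|_{L^2(\Omega_n)} .
$$
It follows that $\ell_n/s_n\to0$. In particular $t_n\le\ell_n\to0$.

Dilate distances by $1/\ell_n$ about $p_n$, and normalise so that $|F_n(p_n)|=1$. We may assume that $t_n/\ell_n\to\tau\in[0,1]$. The spaces converge to $\R^3\times X_\tau$, where $X_0=\R^4/\pm1$, and $s/s_n\to1$ on bounded sets. By Schauder estimates, a subsequence of $F_n$ converges locally uniformly on the smooth part. The limit $F$ is non-zero, closed and coclosed, and satisfies $|F|\le(\tau+r)^{-\delta}$.

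If $\tau=0$, the components of $F$ are harmonic functions on $\R^3\times(\R^4\setminus\{0\})$. Their singularities are removable, since $\delta<2$. They are then bounded and tend to $0$ as $r\to\infty$. So they vanish, a contradiction.

If $\tau>0$, the bundle of $2$-forms is the parallel direct sum of $\Lambda^-X_\tau$ and a trivial flat bundle. The components of $F$ in the latter are bounded harmonic functions. They are constant by Yau's Liouville theorem, and hence zero. So $F$ is a section of $\Lambda^-X_\tau$. The equation $dF=0$ now says that $F$ is pulled back from a closed anti-self-dual form on $X_\tau$. As it decays, it is a multiple of $\nu_\tau$. But each $F_n$ is exact, so $F$ has integral zero over the exceptional sphere. Thus $F=0$, again a contradiction.
\end{proof}

\subsection{Harmonic forms as $t\to0$}

Write $N_j(R)$ for the component of $\{r\le R\}\subset M$ corresponding to $S_j$. Fix a cut-off function $\chi(r)$, equal to $1$ near $[0,\rho]$ and to $0$ near $[2\rho,\infty)$. For holomorphic $S_j$, the form $d(\chi\lambda_t)$ extends to a smooth closed form $\varpi_j$ supported in $N_j(2\rho)$. Its class $x_j\in H^2(M,\R)$ is independent of $t$, because $\chi(\lambda_t-\lambda_{t'})$ is smooth. Let
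$$
\omega_j=\varpi_j+da_j
$$
be the harmonic representative, with $a_j$ chosen as in Lemma \ref{lem:poincare}.

\begin{lemma}\label{lem:harm}
For each holomorphic component $S_j$:
\begin{enumerate}[(i)]
\item $\|\varpi_j\|+\|\omega_j\|\le C$ and $\|a_j\|\le Ct^{1/2}$;
\item $|\omega_j|\le Ct^2\ell^{-1/8}$ outside $N_j(4\rho)$;
\item $t^{-2}\omega_j\to dA_j$ locally uniformly on $Y^{\rm reg}\setminus N_j(4\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the $L^2$ projection onto exact $2$-forms. Since $\varphi_t\wedge\varpi_j$ is closed, $\Pi$ annihilates its Hodge dual. Thus
$$
da_j=-\Pi\varpi_j=-\Pi\big(\varpi_j+*(\varphi_t\wedge\varpi_j)\big).
$$
If $\varphi_t$ is replaced by $\hat\varphi_t$, the expression in brackets vanishes on $N_j(\rho)$, as $\nu_t$ is anti-self-dual. By Theorem \ref{thm:joyce} we may therefore write
\begin{equation}\label{eq:split}
da_j=-t^2\Pi e-\Pi e',\qquad |e'|\le Ct^{5/2}\ell^{-4}.
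\end{equation}
Here $e'$ is supported in $N_j(2\rho)$, and
$$
e=d(\chi\lambda)+*_0\big(\varphi_0\wedge d(\chi\lambda)\big)
$$
is a fixed smooth form supported where $\rho\le r\le2\rho$. As $\int_M\ell^{-8}\le Ct^{-4}$, we get $\|\varpi_j\|\le C$ and $\|e'\|\le Ct^{1/2}$. This proves (i).

Let $\Omega=M\setminus N_j(3\rho)$, and let $h$ be a smooth $2$-form supported in $\Omega$. Then $\Pi h$ is exact, and it is coclosed on the interior of $N_j(3\rho)$. Lemma \ref{lem:weight} gives $|\Pi h|\le C\ell^{-1/4}\|h\|$ on $N_j(2\rho)$. Hence
$$
|\langle\Pi e',h\rangle|=|\langle e',\Pi h\rangle|\le Ct^{5/2}\|h\|\int_M\ell^{-17/4}\le Ct^{9/4}\|h\|,
$$
that is,
\begin{equation}\label{eq:far}
\|\Pi e'\|_{L^2(\Omega)}\le Ct^{9/4}.
\end{equation}
So $\|da_j\|_{L^2(\Omega)}\le Ct^2$. On $\Omega$ the form $da_j=\omega_j$ is coclosed, and Lemma \ref{lem:weight} gives (ii).

By Lemma \ref{lem:poincare}, $\Pi e=db_t$ with $b_t$ and $db_t$ bounded in $L^2$. Any weak limit of $\Pi e$ is thus an exact form $db$ on $Y$ with $e-db$ coclosed, and these conditions determine $db$. Now $A_j-\chi\lambda$ is smooth on $Y$, and
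$$
e+d(A_j-\chi\lambda)=dA_j+*_0\big(\varphi_0\wedge d(\chi\lambda)\big)
$$
is coclosed on $Y^{\rm reg}$, hence on $Y$. So $\Pi e$ converges weakly to $-d(A_j-\chi\lambda)$. With (\ref{eq:split}) and (\ref{eq:far}), this gives weak convergence in (iii). Interior estimates make it locally uniform.
\end{proof}

\subsection{The leading term}

\begin{proof}[Proof of Proposition \ref{prop:dipole}]
The forms $\varpi_1$ and $\varpi_2$ have disjoint supports. So the $3$-form $\Theta=a_1\wedge\omega_2+\varpi_1\wedge a_2$ satisfies $d\Theta=\omega_1\wedge\omega_2$. Put
$$
q=\int_M\Theta\wedge\omega_3^2 .
$$
Suppose $(\varpi_j,a_j)$ is replaced by $(\varpi_j-db_j,a_j+b_j)$, with $b_j$ supported in $N_j(2\rho)$. Then $\Theta$ changes by $-d(b_1\wedge a_2)$, and $q$ is unchanged. We may thus compute $q$ with the forms $\varpi_j$ frozen at one value of $t$, which defines it for every torsion-free $\G$-structure. Along any smooth path, integration by parts gives
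$$
\dot q=\int_M\dot a_1\wedge\omega_2\wedge\omega_3^2+\dot a_2\wedge\omega_1\wedge\omega_3^2+2\,\dot a_3\wedge\omega_1\wedge\omega_2\wedge\omega_3 .
$$
By (\ref{eq:dQ}), $12q$ differs by a constant on $\T$ from the coefficient of $s_1s_2s_3^2$ in $Q(s_1x_1+s_2x_2+s_3x_3)$. We claim that
\begin{equation}\label{eq:lead}
q(\varphi_t)=\pm2\pi^2\,t^4\int_{S_3}A_1\wedge dA_2+o(t^4).
\end{equation}
Granting this, $q(\varphi_t)$ is not constant in $t$. So $Q_{\varphi_t}-Q_{\varphi_{t'}}$ is a non-zero quartic for some $t,t'$, which proves the Proposition.

To prove (\ref{eq:lead}), write $\omega_3^2=\varpi_3^2+d\big(a_3\wedge(\varpi_3+\omega_3)\big)$. Then
$$
q=\int_M\Theta\wedge\varpi_3^2+\int_M\omega_1\wedge\omega_2\wedge a_3\wedge(\varpi_3+\omega_3).
$$
By Lemma \ref{lem:harm}(ii), at each point at least two of the forms $\omega_1$, $\omega_2$ and $\varpi_3+\omega_3$ are bounded by $Ct^{15/8}$. All three are bounded in $L^2$, and $\|a_3\|\le Ct^{1/2}$. So the second integral is $O(t^{17/4})$.

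Near $S_3$, let $\kappa=\sigma\wedge d\sigma$. This form is closed where $r>0$, and its integral over $S^3/\pm1$ is $2\pi^2$. Since $\varpi_3^2=d(\chi^2\lambda_t\wedge d\lambda_t)$ there, we have
$$
\varpi_3^2=d\chi\wedge\kappa+dK_t,\qquad K_t=\Big(\frac{\chi^2t^4}{r^4+t^4}-\chi\Big)\kappa .
$$
Near $r=0$ we have $K_t=-r^4\kappa/(r^4+t^4)$, so $K_t$ is smooth on $M$. In the Eguchi--Hanson metric $|\kappa|=2r^{-2}(r^4+t^4)^{-1/4}$, so $|K_t|\le C\ell^{-3}$. With $Z$ the shell $\{\rho\le r\le2\rho\}$ about $S_3$, we obtain
\begin{equation}\label{eq:two}
q=\int_Za_1\wedge da_2\wedge d\chi\wedge\kappa+\int_{N_3(2\rho)}\omega_1\wedge\omega_2\wedge K_t+o(t^4).
\end{equation}

The first integral is unchanged if a closed form on $Z$ is added to $a_1$. By Lemma \ref{lem:harm}(iii) and the closed range of $d$ on $Z$, we can do this so that $t^{-2}a_1\to A_1$ in $L^2(Z)$. In the second integral, Lemma \ref{lem:harm}(ii) bounds the contribution of $\{r\le\epsilon\}$ by
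$$
Ct^4\int_{r\le\epsilon}\ell^{-13/4}\le Ct^4(\epsilon+t)^{3/4}.
$$
On the rest, $K_t\to-\chi\kappa$ uniformly. We may therefore pass to the limit in (\ref{eq:two}):
\begin{align*}
\lim_{t\to0}t^{-4}q&=\int_{r>0}\big(A_1\wedge dA_2\wedge d\chi\wedge\kappa-\chi\,dA_1\wedge dA_2\wedge\kappa\big)\\
&=-\int_{r>0}d\big(\chi\,A_1\wedge dA_2\wedge\kappa\big)=\pm\lim_{\epsilon\to0}\int_{r=\epsilon}A_1\wedge dA_2\wedge\kappa ,
\end{align*}
where the integrals are taken near $S_3$. As $A_1$ and $A_2$ are smooth there, this is (\ref{eq:lead}).
\end{proof}

\section{Instantons over Joyce's examples}\label{sec:ex}

Give $T^7=\R^7/\Z^7$ coordinates $y_1,\dots,y_7$ and the $\G$-structure
$$
\varphi_0=dy_{123}+dy_{145}+dy_{167}+dy_{246}-dy_{257}-dy_{347}-dy_{356}.
$$
For $c\in\{0,\frac12\}$, let $\Gamma\simeq\Z_2^3$ be generated by
\begin{align*}
\alpha(y)&=(y_1,\,y_2,\,y_3,\,-y_4,\,-y_5,\,-y_6,\,-y_7),\\
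\beta(y)&=(y_1,\,-y_2,\,-y_3,\,y_4,\,y_5,\,\tfrac12-y_6,\,-y_7),\\
\gamma(y)&=(-y_1,\,y_2,\,-y_3,\,y_4,\,c-y_5,\,y_6,\,\tfrac12-y_7).
\end{align*}
Each generator fixes sixteen $3$-tori, and the other non-trivial elements act freely. These orbifolds and their resolutions are due to Joyce \cite{J1}, \cite[Chapter 12]{J2}, who shows that the resulting metrics have holonomy exactly $\G$.
\begin{enumerate}[(a)]
\item If $c=\frac12$, there are twelve singular components, all with $H_j$ trivial. The resolution has $(b_2,b_3)=(12,43)$.
\item If $c=0$, there are eight components with $H_j$ trivial, coming from $\alpha$ and $\beta$. There are eight more with $H_j=\langle\alpha\beta\rangle$, coming from $\gamma$. For each of the latter, either $\zeta_j=\pm e_6$, which is the holomorphic case, or $\zeta_j\perp e_6$. If $l$ of these eight are holomorphic, then $(b_2,b_3)=(8+l,47-l)$.
\end{enumerate}
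Once the holomorphic components are specified, the lines $\R\zeta_j$ range over a connected set. By the continuity argument following Theorem \ref{thm:joyce}, the component $\T$ does not depend on them, up to diffeomorphism.

\begin{theorem}\label{thm:main}
Let $M$ be the manifold in \textup{(a)}, or a manifold in \textup{(b)} with $l\ge1$. Let $\T$ be the connected component of the moduli space containing Joyce's structures $\varphi_t$. There is a non-zero quartic polynomial on $H^2(M,\R)$ such that every line bundle $L$ with $c_1(L)$ outside its zero set has the following property.

For every non-empty open set $U\subset\T$ there is $k_0$ such that, for each $k\ge k_0$, the bundle $L^k\oplus L^{-k}$ carries a smooth $\G$-instanton with holonomy $\SU(2)$ for some $\varphi\in U$.

In particular, the holonomy $\G$ metrics admitting such an instanton are dense in $\T$.
\end{theorem}

\begin{proof}
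A non-zero polynomial does not vanish on the whole integral lattice, so line bundles as in the statement exist. By Criterion \ref{crit} and Proposition \ref{prop:dipole}, it suffices to find three components with $\int_{S_3}A_1\wedge dA_2\ne0$. Take the images of
\begin{align*}
T_1&=\{y_2=y_3=y_7=0,\ y_6=\tfrac14\},&&\text{with }\zeta_1=e_1,\\
T_2&=\{y_1=y_3=0,\ y_5=\tfrac c2,\ y_7=\tfrac14\},&&\text{with }\zeta_2=e_6,\\
T_3&=\{y_4=y_5=y_6=y_7=0\}.
\end{align*}
These tori are fixed by $\beta$, $\gamma$ and $\alpha$ respectively. In case (b), translations by $\frac12$ in $y_1,y_3,y_5$ commute with $\Gamma$ and permute the components coming from $\gamma$ transitively. So we may indeed assume that $S_2$ is holomorphic.

Let $G$ be the Green function of $\R^4/\Z^4$. In terms of the heat kernel $\vartheta_s$ of $\R/\Z$,
$$
G(z_1,z_2,z_3,z_4)=\int_0^\infty\Big(\prod_{i=1}^4\vartheta_s(z_i)-1\Big)ds .
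$$
The function $\vartheta_s$ is even and positive. By the Jacobi triple product, $\vartheta_s'<0$ on $(0,\frac12)$.

\medskip\noindent\emph{The first dipole.}
The four tori over $S_1$ have $y_2=y_3=0$ and $y_6=\pm\frac14$. Two of them have $y_7=0$ and $\zeta_T=e_1$. The other two have $y_7=\frac12$ and $\zeta_T=-e_1$. Since $\iota_{e_1}\varphi_0=dy_{23}+dy_{45}+dy_{67}$, we find
$$
A_1|_{T_3}=-2\pi^2\big(\partial_2f\,dy_3-\partial_3f\,dy_2\big),
$$
where
$$
f(y_2,y_3)=2\big(G(y_2,y_3,\tfrac14,0)-G(y_2,y_3,\tfrac14,\tfrac12)\big).
$$

\medskip\noindent\emph{The second dipole.}
The tori over $S_2$ have $y_1=y_3=0$ and $y_5=\pm\frac c2$. There are $m$ of them with $y_7=\frac14$ and $\zeta_T=e_6$, and $m$ with $y_7=-\frac14$ and $\zeta_T=-e_6$. Here $m=2$ in case (a) and $m=1$ in case (b). The signed sum of their Green functions is even in $y_5$ and independent of $y_2,y_4$. Since $\iota_{e_6}\varphi_0=-dy_{17}+dy_{24}-dy_{35}$, we find
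$$
A_2|_{T_3}=-2\pi^2g\,dy_1,\qquad g(y_1,y_3)=-2m\,\frac{\partial G}{\partial z_4}(y_1,y_3,\tfrac c2,\tfrac14).
$$

\medskip\noindent\emph{The integral.}
Average $f$ over $y_2$ and $g$ over $y_1$. For $n\ne0$, the Fourier coefficients of these averages in $y_3$ are
\begin{align*}
f_n&=2\int_0^\infty e^{-4\pi^2n^2s}\,\vartheta_s(\tfrac14)\big(\vartheta_s(0)-\vartheta_s(\tfrac12)\big)\,ds>0,\\
g_n&=-2m\int_0^\infty e^{-4\pi^2n^2s}\,\vartheta_s(\tfrac c2)\,\vartheta_s'(\tfrac14)\,ds>0 .
\end{align*}
By Parseval's identity,
$$
\int_{S_3}A_1\wedge dA_2=-4\pi^4\int_{T_3}\partial_3f\,\partial_3g\;dy_{123}=-16\pi^6\sum_{n\ne0}n^2f_ng_n<0 .\qedhere
$$
\end{proof}

\begin{remark}
By Criterion \ref{crit}(i), the set of metrics carrying these instantons meets every smooth path along which $Q(c_1(L))$ is not constant. Applying this to a family of parallel segments shows that the set has Hausdorff dimension at least $b_3(M)-1$ in every open subset of $\T$. The bifurcation points are also dense. So there is no open set of metrics in $\T$ over which irreducible solutions stay away from the reducible ones on all the bundles $E_k$.

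We do not claim that the instantons are unobstructed, or that they exist for every $\varphi\in\T$. The argument allows a bifurcating branch to lie over a single metric of the path.
\end{remark}

\end{document}
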